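# THE NATURAL BOUNDARY OF THE ZETA FUNCTION AND OF THE CORRELATION SPECTRUM FOR A TYPICAL QUADRATIC MAP.

Claude

*Autonomous unpublished manuscript*

> ***Abstract.*** *Let $f$ be a real quadratic map without attracting cycle, with parameter outside a set of measure zero, and let $\chi$ be its Lyapunov exponent. By separating the spikes along the critical orbit from a smooth background, we continue the dynamical determinant, the zeta function, and the generating functions of correlations meromorphically to the disc $|z|<e^{\chi/2}$. We then show that the boundary of this disc is a natural boundary for the determinant, for the zeta function, and for the correlations of generic smooth observables. In particular, such correlations do not decay at an exponential rate faster than $e^{-n\chi/2}$.*

**0 Introduction.**

For a uniformly hyperbolic system, time correlations and periodic orbits are governed by one discrete set of complex numbers, the Ruelle–Pollicott resonances [20], [23]. These can be read off the zeros of a *dynamical determinant* $d(z)$, which is an entire function for analytic or $C^\infty$ expanding maps [22], [24]. This fact underlies the cycle expansions used in numerical work [1]. We ask here how much of it survives for a typical chaotic quadratic map: what is the maximal domain of $d$, of the zeta function $\zeta$, and of the generating functions of correlations?

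The closest earlier result is due to G. Keller and T. Nowicki [14]. For Collet–Eckmann maps they continue $\zeta$ meromorphically to a disc of radius $>1$, limited by the weakest expansion rates of the map, and relate its poles to the decay of correlations (on this decay see also L.-S. Young [27]). For polynomials with a finite critical orbit, related determinants are meromorphic in the whole plane (V. Baladi, Y. Jiang and H.H. Rugh [4]). For typical parameters the maximal domain has not, to our knowledge, been determined, and continuation to the whole plane has not been excluded. [Natural boundaries are known in other settings: for susceptibility functions of piecewise expanding maps [5], and for random zeta functions [10], [18]. That discontinuities create essential spectrum is shown in [9]. On decay rates versus Lyapunov exponents, see [11].]

Theorem 6 answers the question. For almost every quadratic map without attracting cycle, the maximal domain is the disc of radius $e^{\chi/2}$, where $\chi$ is the Lyapunov exponent of the absolutely continuous invariant measure (a.c.i.m.). For correlations, maximality is proved for generic smooth observables.

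Our starting point is an idea of D. Ruelle [25], who studied the dependence of the a.c.i.m. on a Misiurewicz map. He writes a density as a background plus inverse square root *spikes* at the points of the critical orbit, and lets the transfer operator act on the two parts separately. The spikes undergo a weighted shift, the $n$-th one having weight about $e^{-n\chi/2}$. We carry out such a separation for a recurrent critical point, with a $C^\infty$ background, and then eliminate the spikes. What remains is a family of operators on the background, holomorphic for $|z|<e^{\chi/2}$, whose determinant is exactly $d(z)$. The spikes are also what stops the continuation. In correlations, a single spike can be detected by a suitable observable. In $d(z)$, a spike shows up as the birth of a periodic orbit when the parameter is varied.

Several tools are borrowed. Cutting the spikes off smoothly is an idea of Baladi and Smania [6]. The splitting of an operator into triangular and trace class parts follows Baladi and Tsujii [7]. Lemma 2 is an argument of Guckenheimer [12] and Nowicki [19]. Lemma 3 is the binding argument of Benedicks and Carleson [8], in the form given by Tsujii [26]. Lemma 11(a) is a variant of the classical argument behind Ostrowski's overconvergence theorem.

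**1 Setup.**

Let $f=f_a$ be the map $x\mapsto a-x^2$, with $-1/4\le a\le2$. If $-x_a$ is its smaller fixed point, the interval $I=[-x_a,x_a]$ is mapped into itself and contains all real periodic points. We write
$$c_n=f^n0\,,\qquad D_n=\prod_{k=1}^{n-1}f'(c_k)\qquad(D_1=1)$$
and assume throughout that
$$\chi=\lim_{n\to\infty}\frac1n\log|D_n|\quad\text{exists and is}>0.\tag{H}$$
Put $R=R(a)=e^{\chi/2}$. Since $2|c_n|=|D_{n+1}/D_n|$, we have $|c_n|=e^{o(n)}$. Therefore
$$S_n=\sum_{k=1}^n\Big|\frac{D_k}{c_k}\Big|=R^{2n+o(n)}\,,\qquad W=\sum_{k\ge1}\frac1{|D_k|}<\infty$$
(with $S_0=0$). Let also $\tau_n=\sum_{k\le n}1/D_k$ and $\tau=\lim\tau_n$. The critical point is *recurrent* if $\liminf|c_n|=0$.

We shall use the following published results. The first three hold under (H).

(F1) There is $\lambda>1$ such that $|(f^n)'(x)|\ge\lambda^n$ whenever $x\in I$ and $f^nx=x$ (Nowicki [19]).

(F2) The derivative grows exponentially along any orbit in $I$ that avoids a neighborhood of $0$. The preimages of $0$ are dense in $I$. There is at most one absolutely continuous invariant probability measure. (See [17].)

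(F3) $\tau\ne0$ (Levin [15]).

(F4) For Lebesgue almost every $a$ such that $f_a$ has no attracting cycle, (H) holds, $\chi$ is the Lyapunov exponent of the a.c.i.m., and the critical point is recurrent (Lyubich [16], Avila and Moreira [2], [3]). These parameters form a set of positive measure [13].

Let $\mathcal L$ be the transfer operator on $L^1$, defined by $\int A\,\mathcal Lv\,dx=\int(A\circ f)\,v\,dx$. Let $\rho(x)\,dx$ be the a.c.i.m. (it is reconstructed in Section 10). Summing over real periodic points, we define for small $|z|$
$$t_n=\sum_{f^nx=x}\frac1{|(f^n)'(x)-1|}\,,\qquad d(z)=\exp\Big(-\sum_{n\ge1}\frac{z^n}nt_n\Big),$$
$$\zeta(z)=\exp\sum_{n\ge1}\frac{z^n}n\sum_{f^nx=x}\frac1{|(f^n)'(x)|}\,,\qquad \mathcal C_{AB}(z)=\sum_{n\ge0}z^n\int(A\circ f^n)\,B\,\rho\,dx .$$
A circle is a *natural boundary* for a function if the function has no meromorphic continuation across any point of the circle.

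Constants $C$ and terms $o(n)$ may depend on $a$, on the number of derivatives considered, and on the compact set in which $z$ varies.

**2 Lemma** (closer returns expand).

*If $x\in I$ and $|f^nx|\le|f^kx|$ for $0\le k<n$, then $|(f^n)'(x)|\ge\lambda^n$.*

Cut the orbit at the successive times when it comes at least as close to $0$ as ever before. This reduces the problem to the case where $|f^kx|>|x|$ for $0<k<n$, and $|f^nx|\le|x|$.

If $|f^nx|=|x|$, then $x$ or $-x$ is fixed by $f^n$, and (F1) applies. Otherwise $x$ belongs to the open subset of $I$ where all these inequalities are strict. Let $J$ be its component, so that $(f^n)'\ne0$ on $J$. At an endpoint $y$ of $J$ the weak inequalities hold, and one of them is an equality. If $|f^ky|=|y|$ with $0<k<n$, the sequence $|f^iy|$ has period $k$ and all its terms are $\ge|y|$. In every case, therefore, $|f^ny|=|y|$, and $|(f^n)'(y)|\ge\lambda^n$. Since $f^n$ has negative Schwarzian derivative, the minimum principle extends this bound to $J$. ∎

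**3 Lemma** (following the critical orbit).

*Let $x,h\in\mathbf C$ satisfy $\sigma=(W|h|+|x|^2)S_{n-1}\le1/10$. Then, for $1\le k\le n$,*
$$|f_{a+h}^kx-c_k-D_k(\tau_kh-x^2)|\le2\sigma|D_k|(W|h|+|x|^2),\tag{3.1}$$
$$|(f_{a+h}^k)'(x)+2xD_k|\le6\sigma|xD_k|,\tag{3.2}$$
$$|f_{a+h}^kx-c_k|\le|c_k|/5\quad\text{if }k<n.\tag{3.3}$$

Write $u_k=f_{a+h}^kx-c_k$ and $\epsilon_k=u_k/2c_k$. Then $u_1=h-x^2$ and $u_{k+1}=h+f'(c_k)(1+\epsilon_k)u_k$. Hence
$$\frac{u_k}{D_k}=-x^2P_{1k}+h\sum_{i=1}^k\frac{P_{ik}}{D_i}\,,\qquad P_{ik}=\prod_{i\le l<k}(1+\epsilon_l).$$
If $\sum_{l<k}|\epsilon_l|\le\sigma$, then $|P_{ik}-1|\le2\sigma$. This gives (3.1), and also $|\epsilon_k|\le(W|h|+|x|^2)|D_k/c_k|$. By induction, $\sum_{l<n}|\epsilon_l|\le\sigma$, whence (3.3). Finally $(f_{a+h}^k)'(x)=-2xD_k\prod_{l<k}(1+2\epsilon_l)$, whence (3.2). ∎

**4 Construction of the branches.**

We construct a countable family of *branches* $\omega$. Each consists of an open interval $J_\omega\subset(-3,3)$ whose closure avoids $0$, an integer $p_\omega\ge1$, and a function $\xi_\omega\ge0$ in $C_c^\infty(J_\omega)$. For some $\lambda_1\in(1,R)$ they will satisfy:

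(i) $\sum_\omega\xi_\omega=1$ on $I\setminus\{0\}$;

(ii) $f^{p_\omega}J_\omega\subset(-3,3)$, and $|(f^{p_\omega})'|\ge\lambda_1^{p_\omega}$ on $J_\omega$;

(iii) $|f^kx|>|x|$ if $x\in J_\omega$ and $0<k<p_\omega$.

(Inner branches) Choose $\xi\ge0$ in $C_c^\infty(\frac12,2)$ with $\sum_{j\in\mathbf Z}\xi(2^jx)=1$ for $x>0$. For $j\ge j_0$ and $\omega=(j,\pm)$, let $J_\omega=\pm(2^{-j-1},2^{-j+1})$ and $\xi_\omega(x)=\xi(\pm2^jx)$. Let $p_\omega=p_j$ be the largest $p$ such that $S_{p-1}\le4^j/160$. Then
$$R^{p_j}=2^{j+o(j)},$$
and Lemma 3 applies with $h=0$, $n=p_j$, $|x|\le4\cdot2^{-j}$. On $J_\omega$ it gives $|(f^{p_j})'|=2^{j+o(j)}$, and $|f^kx|\ge\frac45|c_k|\ge2^{-o(j)}$ for $0<k<p_j$. Thus (ii) and (iii) hold if $j_0$ is large.

(Outer branches) Let $x\in I$, $|x|\ge2^{-j_0}$. If there is a first $p\ge1$ with $|f^px|\le|x|$, then $|(f^p)'(x)|>1$ by Lemma 2. If there is none, (F2) gives some $p$ with $|(f^p)'(x)|>1$. In both cases $|f^kx|>|x|$ for $0<k<p$. These inequalities persist on the closure of a small neighborhood of $x$. By compactness finitely many such neighborhoods suffice, and we complete the partition of unity with functions supported in them. After decreasing $\lambda_1$, we have (i)–(iii).

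We denote by $\psi_\omega$ the inverse of $f^{p_\omega}|J_\omega$, and put $g_\omega=(\xi_\omega\circ\psi_\omega)\,|\psi'_\omega|$. Thus
$$\mathcal L^{p_\omega}(\xi_\omega v)=g_\omega\cdot(v\circ\psi_\omega),\qquad|\psi_\omega'|\le\lambda_1^{-1}.$$

**5 Consequences.**

(Slices) Let $\omega=(j,\pm)$, $1\le k\le p_j$, and $\ell=4^{-j}|D_k|$. By Lemma 3, $f^k(2^{-j}t)=c_k-4^{-j}D_kH(t)$, where $H$ is holomorphic in $|t|<4$ with $|H|\le20$ and $|H'(t)|\ge|t|$. The derivatives of $H$ on $[-2,2]$ are thus bounded independently of $j,k$. Also $\ell\le C$, because $f^kJ_\omega\subset I$. Let $\|v\|_{q,j}$ be the $C^q$ norm of $t\mapsto v(2^{-j}t)$ on $[-2,2]$. We obtain
$$\operatorname{supp}\mathcal L^k(\xi_\omega v)\subset\{\ell/5\le|y-c_k|\le5\ell\}\,,\qquad\|\mathcal L^k(\xi_\omega v)\|_{C^q}\le C\,2^{-j}\ell^{-q-1}\|v\|_{q,j}.\tag{5.1}$$
The same description shows that, for smooth $B$, the norms $\|B\circ f^k\|_{q,j}$ are bounded uniformly for $0\le k\le p_j$. When $k=p_j$ we have $\ell=2^{o(j)}$, so that
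$$\|g_\omega\|_{C^q}+\|\psi'_\omega\|_{C^q}\le R^{-p_\omega+o(p_\omega)}\qquad\text{for every }q.\tag{5.2}$$

(Spikes) Let $\Xi_k=\sum_{p_\omega>k}\xi_\omega$. For large $k$ only inner branches contribute, and $p_j>k$ means $S_k\le4^j/160$. Therefore
$$\Xi_k(x)=1\ \text{ if }\ 0<x^2S_k\le\tfrac1{640}\,,\qquad\Xi_k(x)=0\ \text{ if }\ x^2S_k\ge\tfrac1{40}.\tag{5.3}$$
In particular $\int\Xi_k=R^{-k+o(k)}$. For smooth $\phi$ we call $\mathcal L^k(\Xi_k\phi)$ the $k$-th *spike*. It lives on one side of $c_k$, where its leading term is $\phi(0)|D_k|^{-1/2}|y-c_k|^{-1/2}$.

(Expansion) For $x\in I$ and $n\ge1$,
$$|(f^n)'(x)|\ge C^{-1}\lambda_1^n\min_{0\le k<n}|f^kx|.\tag{5.4}$$
Indeed, if the minimum is not $0$, we may cut the orbit into blocks using the branches. Complete blocks are handled by (ii). An incomplete last block, starting at $y$ and of length $k$, contributes at least $|yD_k|$ if its branch is inner, and at least a constant if its branch is outer.

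**6 Theorem.**

*(a) Assume (H). Then $d$ extends holomorphically, and $\zeta$ meromorphically, to the disc $|z|<R=e^{\chi/2}$. If $A$ is bounded and $B\in C^\infty(I)$, then $d\cdot\mathcal C_{AB}$ extends holomorphically to the same disc.*

*(b) Assume also that the critical point is recurrent. Let $B\in C^\infty(I)$ be such that $\sum_kB(c_k)z^k$ is not a rational function. Then $|z|=R$ is a natural boundary of $\mathcal C_{AB}$ for a residual set of $A\in C^\infty(I)$.*

*(c) For Lebesgue almost every $a$ such that $f_a$ has no attracting cycle, $|z|=R$ is a natural boundary of $d$ and of $\zeta$.*

[By (F4), the hypotheses on $f$ in (a) and (b) hold for almost every such $a$. The condition on $B$ holds for every nonconstant polynomial. Indeed, a linear recurrence for $B(c_k)$ would make a nontrivial combination of the polynomials $B\circ f^i$ vanish at infinitely many points, while these polynomials have distinct degrees. It also holds for a residual set of $B$, because each Hankel determinant of $(B(c_k))$ is a nonzero polynomial in the values of $B$ at finitely many distinct points.]

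**7 Analysis.**

The following description is only a guide to the proof. Mass near $0$ travels along the critical orbit as a spike, and the slice coming from $J_\omega$ rejoins the background after $p_\omega$ steps. By (5.2) this slice has size about $R^{-p_\omega}$ in *every* $C^q$ norm. If each time step is given the weight $z$, the return operator on the background is therefore as good as the transfer operator of a $C^\infty$ expanding map, as long as $|z|<R$. This leads to (a).

For (b) and (c) we produce functions that behave like $(z/R)^n$ inside the circle. They come from observables that see only the spikes of order $\ge n$, or from differences $d_b-d_a$ of determinants with $|b-a|\approx R^{-2n}$. If there were a continuation, these functions would grow very little with $n$ at some points outside the circle. Their $n$-th coefficients would then be exponentially smaller than the weight $R^{-n}$ of the $n$-th spike, and we shall see that they are not.

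**8 The operator $\mathcal M_z$ and its determinant.**

We view $(-3,3)$ as a subset of $\mathbf T=\mathbf R/2\pi\mathbf Z$, and work in the Sobolev space $\mathcal H=H^1(\mathbf T)$. The functions $e_k=e^{ikx}$ form an orthogonal basis, with norms proportional to $\langle k\rangle=(1+k^2)^{1/2}$. Fix $s\in\{0,1\}$ and define
$$\mathcal M_\omega\phi=g_\omega(\psi'_\omega)^s\cdot(\phi\circ\psi_\omega)\,,\qquad\mathcal M_z=\sum_\omega z^{p_\omega}\mathcal M_\omega .$$
Let $N_{\omega q}=\|g_\omega(\psi'_\omega)^s\|_{C^q}$. By (5.2), $\sum_\omega|z|^{p_\omega}N_{\omega q}<\infty$ for every $q$ when $|z|<R^{1+s}$, and $z$ will stay in this disc. Since $\|\phi\|_\infty\le C\|\phi\|_{\mathcal H}$ and $\int|(\phi\circ\psi_\omega)'|^2\le\int|\phi'|^2$, we have $\|\mathcal M_\omega\|\le CN_{\omega1}$.

The matrix elements of $\mathcal M_\omega$ are
$$m_\omega(k,l)=\frac1{2\pi}\int g_\omega(\psi'_\omega)^s\,e^{i(l\psi_\omega(y)-ky)}\,dy .$$
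Fix $\theta\in(\lambda_1^{-1},1)$. If $|k|\ge\theta|l|$, the derivative of the phase has modulus at least $|k|/C$. Its higher derivatives are at most $C|k|$, uniformly in $\omega$, by (5.2). Integrating by parts $q$ times,
$$|m_\omega(k,l)|\le CN_{\omega q}\langle k\rangle^{-q}\qquad\text{if }|k|\ge\theta|l|.\tag{8.1}$$
Let $\mathcal K_\omega$ keep the matrix elements with $|k|\ge\theta|l|$, and let $\mathcal T_\omega=\mathcal M_\omega-\mathcal K_\omega$. By (8.1), $\mathcal K_\omega$ has trace norm $\le CN_{\omega4}$. Summing over $\omega$ we get $\mathcal M_z=\mathcal T_z+\mathcal K_z$, where both terms are bounded and holomorphic in $z$.

The operator $\mathcal T_z$ sends $e_l$ into the span of the $e_k$ with $|k|<\theta|l|$. Hence $\mathcal T_z^me_l=0$ for $m>C\log\langle l\rangle+1$. For every $w\in\mathbf C$ we may thus define
$$(1-w\mathcal T_z)^{-1}e_l=\sum_mw^m\mathcal T_z^me_l .$$
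This is a trigonometric polynomial of degree $\le|l|$ and of norm $\le C\langle l\rangle^C$, locally uniformly in $(w,z)$. So $(1-w\mathcal T_z)^{-1}$ maps $C^\infty(\mathbf T)$ to itself, holomorphically in $(w,z)$. Using (8.1) with $q$ large, we see that
$$\mathcal Q_{w,z}=w(1-w\mathcal T_z)^{-1}\mathcal K_z$$
is a holomorphic family of trace class operators on $\mathcal H$, and of bounded operators from $\mathcal H$ to each $C^q$. In particular,
$$d^{(s)}(z)=\det(1-\mathcal Q_{1,z})\qquad\text{is holomorphic for }|z|<R^{1+s}.$$

For small $|z|$ and $|w|\le1$, the operators $w\mathcal M_z$ and $w\mathcal T_z$ have small norm, and $1-\mathcal Q_{w,z}=(1-w\mathcal T_z)^{-1}(1-w\mathcal M_z)$. The $w$-derivative of $\log\det(1-\mathcal Q_{w,z})$ is then the trace of $\mathcal T_z(1-w\mathcal T_z)^{-1}-\mathcal M_z(1-w\mathcal M_z)^{-1}$. Therefore
$$\log d^{(s)}(z)=-\sum_{m\ge1}\frac1m\operatorname{tr}(\mathcal M_z^m-\mathcal T_z^m).\tag{8.2}$$

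For $s=0$ we also define $\mathcal R_z=(1-\mathcal Q_{1,z})^{-1}(1-\mathcal T_z)^{-1}$. This equals $(1-\mathcal M_z)^{-1}$ for small $|z|$. Fredholm theory and the identity $\mathcal R_z=(1-\mathcal T_z)^{-1}+\mathcal Q_{1,z}\mathcal R_z$ show that $d^{(0)}(z)\mathcal R_z$ maps $C^\infty(\mathbf T)$ to itself, holomorphically for $|z|<R$.

**9 Counting periodic orbits.**

We expand (8.2) over words $\omega_1\cdots\omega_m$. The expansion converges in trace norm. A product of the $\mathcal T_\omega$ has zero diagonal. The corresponding product of the $\mathcal M_\omega$ has the form $\phi\mapsto g\cdot(\phi\circ\psi)$, with $\psi$ a contraction defined on an interval. The sum of its diagonal elements is
$$\sum_k\frac1{2\pi}\int g(y)\,e^{ik(\psi(y)-y)}\,dy .$$
Since $|\psi(y)-y|<2\pi$, Poisson's formula shows that this is $g(x)/(1-\psi'(x))$ if $\psi$ has a fixed point $x$, and $0$ otherwise. Let $n=p_{\omega_1}+\cdots+p_{\omega_m}$. A fixed point $x$ of $\psi$ satisfies $f^nx=x$, and with $\Lambda=(f^n)'(x)$ the word contributes
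$$z^n\,\frac{\Lambda^{-s}}{|\Lambda-1|}\prod_{i=1}^m\xi_{\omega_i}(f^{p_{\omega_1}+\cdots+p_{\omega_{i-1}}}x).\tag{9.1}$$

Given $x$ with $f^nx=x$, call *tiling* a decomposition of the cycle $\mathbf Z/n\mathbf Z$ into consecutive arcs $[k,k+p_\omega)$, each labelled by a branch $\omega$. Its *weight* is the product of the $\xi_\omega(f^kx)$ over its arcs. The words in (9.1) are the tilings with $m$ arcs, one of which starts at $0$. We may average over the $n$ cyclic shifts of $x$. The factor $1/m$ in (8.2) is then replaced by $1/n$, and the sum extends over all tilings.

We claim that the total weight of the tilings is $1$. Choose $k_0$ so that $|f^{k_0}x|$ is minimal. By (iii), an arc of positive weight cannot pass over $k_0$, so one arc starts at $k_0$. Starting there, choose successive branches at random with the probabilities $\xi_\omega$, which add up to $1$ by (i). By (iii) again, this process cannot jump over $k_0+n$. It therefore produces a tiling with probability $1$, as claimed.

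Consequently
$$\log d^{(s)}(z)=-\sum_n\frac{z^n}n\sum_{f^nx=x}\frac{\Lambda^{-s}}{|\Lambda-1|}.$$
Thus $d=d^{(0)}$. Since $(1-\Lambda^{-1})/|\Lambda-1|=1/|\Lambda|$, we also have
$$\zeta=d^{(1)}/d\,,\qquad\text{with }d^{(1)}\text{ holomorphic for }|z|<R^2\text{ and }d^{(1)}(0)=1.\tag{9.2}$$

**10 Spikes and background.**

From now on $s=0$. On $L^1(I)$ the operator $\mathcal M_z$ has norm $\le|z|$ when $|z|\le1$. If $v$ is smooth with support in $I$, we thus have $\mathcal R_zv=\sum_m\mathcal M_z^mv$ for $|z|<1$, and
$$\sum_{n\ge0}z^n\mathcal L^nv=\sum_{k\ge0}z^k\mathcal L^k(\Xi_k\mathcal R_zv).\tag{10.1}$$
[Apply $1-z\mathcal L$ to the right-hand side, written as a sum over $\omega$ and $k<p_\omega$. The sum telescopes to $(1-\mathcal M_z)\mathcal R_zv=v$.]

Take $v\ge0$ with $\int v=1$. For $0<z<1$ we have $\mathcal R_zv\ge0$ and $\int\mathcal R_zv\le(1-z)^{-1}$. The pole at $z=1$ is therefore at most simple, and $\phi_*=\lim_{z\to1}(1-z)\mathcal R_zv$ is a smooth nonnegative fixed point of $\mathcal M_1$. By (10.1),
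$$\rho=\sum_{k\ge0}\mathcal L^k(\Xi_k\phi_*)$$
is an invariant probability density, hence the density of the a.c.i.m.

We have $\phi_*(0)>0$. Indeed, by (F2) there are $x,n$ with $\phi_*(x)>0$ and $f^nx=0$. If $\phi_*$ and $\xi_\omega$ are positive at a point $y$, then $\phi_*=\mathcal M_1\phi_*$ is positive at $f^{p_\omega}y$. Starting from $x$ we obtain a chain of such points, which by (iii) cannot jump over time $n$.

Now let $A$ be bounded, and let $B$ be smooth (and extended smoothly outside $I$). Then
$$\mathcal C_{AB}(z)=\sum_\omega\sum_{i<p_\omega}\sum_{n\ge0}z^n\int(A\circ f^{n+i})(B\circ f^i)\,\xi_\omega\phi_*\,dx .$$
The terms with $n+i\ge p_\omega$ add up to $\sum_nz^n\int A\,\mathcal L^nv_z$, where
$$v_z=\sum_\omega\sum_{i<p_\omega}z^{p_\omega-i}\mathcal L^{p_\omega}\big(\xi_\omega\phi_*\,(B\circ f^i)\big).$$
By (5.1), $v_z$ is holomorphic for $|z|<R$ with values in every $C^q$. We apply (10.1) to $v_z$, and collect the remaining terms according to $k=n+i$. This gives
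$$d(z)\,\mathcal C_{AB}(z)=\sum_{k\ge0}z^k\int(A\circ f^k)\,\Xi_k\,\phi_{k,z}\,dx,\tag{10.2}$$
$$\phi_{k,z}=d(z)\Big[\mathcal R_zv_z+\phi_*\sum_{i=0}^kz^{-i}B\circ f^i\Big].$$
The $k$-th term is holomorphic for $|z|<R$, and by (5.3) it is at most $\max(1,|z|)^kR^{-k+o(k)}$ in modulus. Together with Section 9, this proves Theorem 6(a). ∎

**11 Lemma** (two estimates from potential theory).

*(a) Let $0<r_0<r_1<1$, let $\Omega=\{r_0<|z|<1\}$, and let $\Delta$ be an open disc of radius $r_2$ centered on the unit circle. There is $\kappa=\kappa(r_0,r_1,r_2)>0$ with the following property. Let $\epsilon>0$, and let $g\not\equiv0$ be holomorphic in $\Omega$. For $n$ in an infinite set, let $F_n$ be holomorphic in $\Omega$ and $G_n$ holomorphic in $\Delta$, with $F_n=gG_n$ in $\Omega\cap\Delta$. Suppose that*
$$|F_n(z)|\le|z|^ne^{\epsilon n+o(n)}\ \text{ locally uniformly in }\Omega\,,\qquad|G_n|\le e^{\epsilon n+o(n)}\ \text{ uniformly in }\Delta .$$
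*Then $|F_n|\le r_1^ne^{(\epsilon-\kappa)n+o(n)}$ uniformly on $|z|=r_1$.*

*(b) For each $\epsilon'>0$ there is $t_0\in(0,1/8]$ with the following property. Let $u\le M$ be subharmonic in $|t|<1$. Suppose that $u\le M'$, where $M'\le M$, on a closed subset of $(-1,0]$ of measure $\ge1-2t_0$. Then $u\le M'+\epsilon'(M-M')$ for $|t|\le4t_0$.*

This is proved in Appendix A. The essential point in (a) is that $\kappa$ does not depend on $\epsilon$.

**12 The natural boundary for correlations.**

We prove Theorem 6(b). Let $\Delta$ run through a countable family of discs centered on $|z|=R$, with dense centers and arbitrarily small radii. Let $X_{\Delta N}$ be the set of $A\in C^\infty(I)$ such that $\mathcal C_{AB}$ extends holomorphically to $\Delta$ with modulus $\le N$. If $\mathcal C_{AB}$ continues meromorphically across some point of the circle, then $A$ belongs to one of these sets. Each $X_{\Delta N}$ is convex, symmetric, and closed (by Montel's theorem). It suffices to show that it has empty interior.

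Suppose not. Then there is $q_0$ such that, for all $A\in C^\infty(I)$, the function $\mathcal C_{AB}$ extends to $\Delta$ with
$$\sup_\Delta|\mathcal C_{AB}|\le C\|A\|_{C^{q_0}}.\tag{12.1}$$

(The am**plitude** of the spikes) For $1<|z|<R$ put
$$\Phi(z)=d(z)\Big[(\mathcal R_zv_z)(0)+\phi_*(0)\sum_{i\ge0}z^{-i}B(c_i)\Big],$$
where $c_0=0$. If $\Phi$ vanished identically, the last sum would be meromorphic on the whole sphere, hence rational, contrary to our assumption. We may thus fix $r\in(1,R)$ such that $\Phi$ has no zero on $|z|=r$. On the support of $\Xi_k$, (5.3) and (3.1) give $|x|\le R^{-k+o(k)}$, and $|f^ix-c_i|\le R^{2(i-k)+o(k)}$ for $i\le k$. Therefore
$$|\phi_{k,z}-\Phi(z)|\le|z|^{-k}e^{o(k)}\qquad\text{on }\operatorname{supp}\Xi_k.\tag{12.2}$$

(An isolated spike) The numbers $\mu_n=\min_{1\le k\le n}|c_k|=e^{o(n)}$ tend to $0$. Since $\prod_{n\ge2}(1-n^{-2})>0$, there are infinitely many $n$ with $\mu_n<(1-n^{-2})\mu_{n-1}$. We restrict $n$ to these values. They satisfy
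$$\min_{1\le k<n}|c_n-c_k|\ge n^{-2}\mu_{n-1}=e^{o(n)}.\tag{12.3}$$

(The observable) Let $\epsilon>0$, and choose $q$ with $e^{q\epsilon}\ge R^2$. Let $\alpha$ be the $q$-th derivative of a nonzero nonnegative function in $C_c^\infty(\frac12,1)$. Integration by parts shows that $\int\alpha(t)t^{-1/2}dt\ne0$, and we multiply $\alpha$ by a constant to make this integral $1$. Define
$$A_n(y)=\alpha\big(e^{\epsilon n}(c_n-y)\operatorname{sgn}D_n\big)\,,\qquad\beta_k=\int(A_n\circ f^k)\,\Xi_k\,dx\,,\qquad F_n=d\cdot\mathcal C_{A_nB}.$$
Then $|\beta_k|\le R^{-k+o(k)}$. By (3.1), the integrand of $\beta_n$ vanishes unless $x^2\le2e^{-\epsilon n}/|D_n|$. In this region $x^2S_n\to0$, so that $\Xi_n=1$ and $f^nx=c_n-D_nx^2(1+o(1))$. Since $\int\alpha(t^2)\,dt=1$, we get
$$\beta_n=(1+o(1))\,e^{-\epsilon n/2}|D_n|^{-1/2}=R^{-n}e^{-\epsilon n/2+o(n)}.\tag{12.4}$$

The terms $k<n$ of (10.2) are negligible. To see this, write the $k$-th integral as $\int A_n\,\mathcal L^k(\Xi_k\phi_{k,z})$. The term $k=0$ and the outer branches give functions of bounded $C^q$ norm. For $k\ge1$, consider an inner slice whose support meets that of $A_n$. It has $\ell\ge e^{-o(n)}$ by (5.1) and (12.3), hence $C^q$ norm $\le2^{-j}e^{o(n)}$. After summing over $j$ and integrating by parts $q$ times, we bound each integral by $e^{-q\epsilon n+o(n)}$. The terms $k<n$ thus contribute at most $R^{-n+o(n)}$.

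For the terms $k\ge n$ we use (12.2). Altogether, locally uniformly in $1<|z|<R$,
$$F_n(z)=\Phi(z)\sum_{k\ge n}\beta_kz^k+O(R^{-n+o(n)}).\tag{12.5}$$

In particular $|F_n(z)|\le|z/R|^ne^{o(n)}$. By (12.1), $|\mathcal C_{A_nB}|\le Ce^{q_0\epsilon n}$ in $\Delta$. We apply Lemma 11(a) in the variable $z/R$, with $g=d$. It yields $\kappa>0$, independent of $\epsilon$, such that
$$|F_n|\le(r/R)^ne^{(q_0\epsilon-\kappa)n+o(n)}\qquad\text{on }|z|=r .$$
Dividing (12.5) by $\Phi$ and using Cauchy's inequality on this circle,
$$|\beta_n|\le R^{-n}\big(e^{(q_0\epsilon-\kappa)n}+r^{-n}\big)e^{o(n)}.$$
For small $\epsilon$ this contradicts (12.4). ∎

**13 Lemma** (continuation of periodic orbits).

*Let $f_b$ satisfy (5.4). There are $\eta_1\in(0,1/2)$ and $\lambda_2>1$, depending only on the constants in (5.4), with the following property. Let $(x_j)_{j\in\mathbf Z/n\mathbf Z}$ be a real periodic orbit of $f_b$ with all $|x_j|\ge\delta$. Then, for $|h|<\eta_1^2\delta^2$, there is a periodic orbit $(x_j+u_j(h))$ of $f_{b+h}$, holomorphic in $h$ and real for real $h$, with $u_j(0)=0$ and $|u_j|\le\eta_1\delta$. Its multiplier has modulus $\ge\lambda_2^n$.*

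We have to solve $u_{j+1}=f_b'(x_j)u_j+h-u_j^2$. It suffices to solve
$$u_j=\sum_{i\ge0}\frac{u_{j+i}^2-h}{(f_b^{i+1})'(x_j)}.$$
By (5.4), $\sum_i|(f_b^{i+1})'(x_j)|^{-1}\le C_0/\delta$. If $2C_0\eta_1<1$, the right-hand side is therefore a contraction of the ball $\max|u_j|\le\eta_1\delta$ into itself. Applying (5.4) to many turns of the orbit shows that the multiplier at $h=0$ has modulus $\ge\lambda_1^n$. We may thus take $\lambda_2=(1-\eta_1)\lambda_1$, with $\eta_1$ small. ∎

**14 The coefficients of $d$ as functions of the parameter.**

Write $d_b(z)=\sum_k\gamma_k(b)z^k$ for the determinant of $f_b$. Let $E$ be a set of parameters satisfying (H), for which (5.4) holds with the same constants. Fix $a\in E$ with recurrent critical point. The quantities $c_n,D_n,S_n,W,\tau$ refer to $a$, and we write $b=a+h$.

(Low periods) Let $b\in E$ with $W|h|S_n\le1/20$. Every real periodic point $y$ of $f_b$ of period $k\le n$ satisfies
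$$y^2>\frac1{20S_n}.\tag{14.1}$$
Otherwise (3.3) would give $|c_k|\le\frac54|y|$. Then (3.2) would give $|(f_b^k)'(y)|\le3|y||c_k|S_n\le4y^2S_n<1$, contradicting (F1).

We may therefore use Lemma 13 both at $a$ and at $b$. If $|h|<\eta/S_n$, with $\eta>0$ small, continuation along the segment $[a,b]$ is a bijection between the real fixed points of $f_a^k$ and those of $f_b^k$, for each $k\le n$. [The continued points are simple roots of $f^kx-x$, so that continuation is unique.] There are at most $2^k$ such points. Each contributes $\pm1/(\Lambda(b)-1)$ to $t_k(b)$, where $\Lambda(b)$ is its multiplier and the sign is constant. Hence $t_k$ agrees on $E$ with a function holomorphic in the disc $|h|<\eta/S_n$ and bounded by $C2^k$. Exponentiating, and applying Cauchy's inequality on $|z|=1/3$, we find:

*There is $\Gamma_n$, holomorphic in $|b-a|<\eta/S_n$, with $|\Gamma_n|\le C3^n$, which equals $\gamma_n$ at the points of $E$ in this disc.*

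(Closest returns) From now on $m$ runs through the infinitely many times at which $|c_m|<|c_k|$ for $1\le k<m$. Put $\delta_m=|c_m/D_m|$. By Lemma 2,
$$\delta_mS_{m-1}=\sum_{i=1}^{m-1}\frac{|c_m|}{|c_{m-i}|}\,\frac1{|(f^i)'(c_{m-i})|}\le\sum_{i=1}^{m-1}\frac{|c_m|}{|c_{m-i}|}\,\lambda^{-i}.$$
The ratios $|c_m/c_{m-i}|$ are at most $1$. For fixed $i$ they tend to $0$, because $f^ic_{m-i}=c_m\to0$ while $f^i0\ne0$. Thus
$$\delta_mS_{m-1}\to0\,,\qquad\text{and}\quad\delta_m\le2/S_m\ \text{ for large }m.\tag{14.2}$$

(Birth of an orbit) Using (F3), we define the *window* $|h|\le2\delta_m/|\tau|$. Let $b\in E$ be in the window, with $m$ large. Call a real periodic orbit of $f_b$, of period $m$, *central* if it contains a point $y$ with $y^2\le1/(20S_{m-1})$. For such a point, (3.1) gives $\frac45y^2\le|y/D_m|+C\delta_m$. Since $D_m^{-2}=o(\delta_m)$, it follows that $y^2\le C\delta_m$.

By (14.2), there is thus a wide gap between the distances to $0$ of central and of noncentral orbits. The continuation of Lemma 13 cannot cross this gap, so it matches the noncentral orbits of $f_a$ with those of $f_b$. Orbits of period $<m$ are matched as before. Since $\gamma_m$ is $-t_m/m$ plus a polynomial in $t_1,\dots,t_{m-1}$, we obtain, for $b\in E$ in the window,
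$$\gamma_m(b)=\tilde\Gamma_m(b)-\Sigma_m(b).\tag{14.3}$$
Here $\tilde\Gamma_m$ is holomorphic in the complex window, with $|\tilde\Gamma_m|\le C3^m$, and $m\Sigma_m(b)\ge0$ is the contribution of the central orbits to $t_m(b)$.

We parametrize part of the window by
$$b(t)=a+\frac{t\delta_m-c_m/D_m}\tau\,,\qquad|t|<1 .$$
For $y^2\le C\delta_m$, (3.1) and (14.2) give, uniformly,
$$\frac{f_{b(t)}^my-y}{D_m}=t\delta_m-y^2+o(\delta_m).$$
Fix $t_0>0$, and let $m$ be large. If $t\le-t_0$ there is no central orbit. If $t\ge t_0$, the above expression changes sign between $y=0$ and $y=2\delta_m^{1/2}$. There is then a central orbit, whose multiplier has modulus $\le6|c_mD_m|^{1/2}$ by (3.2). For $b(t)\in E$ we have thus
$$\Sigma_m(b(t))=0\ \text{ if }t\le-t_0\,,\qquad\Sigma_m(b(t))\ge R(a)^{-m+o(m)}\ \text{ if }t\ge t_0.\tag{14.4}$$

**15 The natural boundary for $d$ and $\zeta$.**

We prove Theorem 6(c). By (9.2), a meromorphic continuation of $\zeta$ across a point of $|z|=R$ gives one of $d$, so it suffices to treat $d$. Suppose that the assertion fails on a set of parameters which is not null. By (F4) we may assume that these parameters satisfy (H) and have a recurrent critical point.

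(Choice of a uniform set) By countable additivity, there are an open disc $\Delta_0$ and a non-null set $Z$ of these parameters with the following property: for $b\in Z$, the disc $\Delta_0$ meets the circle $|z|=R(b)$, and $d_b$ extends to a bounded holomorphic function on $\Delta_0$. By Lindelöf's theorem there is $R_*>1$, with $|z|=R_*$ meeting $\Delta_0$, such that
$$Z_\epsilon=\{b\in Z:|\log(R(b)/R_*)|<\epsilon\}$$
is non-null for every $\epsilon>0$.

Put $R_-=R_*e^{-2\epsilon}$. There is $r_2>0$ such that, for all small $\epsilon$, $\Delta_0$ contains a disc of radius $r_2R_-$ centered on $|z|=R_-$. Let $\kappa$ be given by Lemma 11(a) with this $r_2$, and with $r_0=R_*^{-1/2}$, $r_1=R_*^{-1/4}$. Now fix a small $\epsilon<\kappa/5$. Let $t_0$ be given by Lemma 11(b) with $\epsilon'=\epsilon/(\kappa+\log3R_*)$.

By part (a) of the theorem and countable additivity, there are $N$ and a non-null set $E\subset Z_\epsilon$ on which (5.4) holds with fixed constants, and
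$$|\gamma_k(b)|\le NR_-^{-k}\ \text{ for all }k\,,\qquad\sup_{\Delta_0}|d_b|\le N.\tag{15.1}$$
Choose $a\in E$ which is a Lebesgue density point of the closure $\bar E$. Section 14 applies to $E$ and $a$. [We shall use that bounds on continuous functions pass from $E$ to $\bar E$.]

(Regularity of the coefficients) Apply Lemma 11(b) to $\log|\Gamma_k(a+t\eta/S_k)|$, using (15.1) and the density of $\bar E$ at $a$. For large $k$ we get $|\Gamma_k|\le Ce^{\epsilon k}R_-^{-k}$ in the disc $|b-a|\le4t_0\eta/S_k$. We use Schwarz's lemma inside this disc and (15.1) outside. After increasing $C$ to cover small $k$, we have for all $k$ and all $b\in E$
$$|\gamma_k(b)-\gamma_k(a)|\le Ce^{\epsilon k}R_-^{-k}|b-a|S_k.\tag{15.2}$$

(What the continuation implies) Let $m$ be a closest return time, and let $b\in E$ be in the window. By (14.2), $|b-a|S_k\le R(a)^{2(k-m)}e^{o(m)}$ for $k\le m$. We use (15.2) for $k\le m$ and (15.1) for $k>m$. Since $r_0R(a)^2>1$, we obtain
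$$|d_b(z)-d_a(z)|\le|z/R_-|^me^{\epsilon m+o(m)}$$
locally uniformly for $r_0<|z/R_-|<1$. Also $|d_b-d_a|\le2N$ in $\Delta_0$. Lemma 11(a), with $g=1$, and Cauchy's inequality now give
$$|\gamma_m(b)-\gamma_m(a)|\le R_-^{-m}e^{(\epsilon-\kappa)m+o(m)}.\tag{15.3}$$
This is uniform over $b\in E$ in the window, because the lemma applies to any choice of one $b$ for each $m$.

(The contradiction) The function $G(t)=\tilde\Gamma_m(b(t))-\gamma_m(a)$ is holomorphic in $|t|<1$ and bounded by $C3^m$. Suppose that $-1<t\le-t_0$ and $b(t)\in E$. Then $\Sigma_m=0$ by (14.4), so $|G(t)|$ is bounded by the right-hand side of (15.3). By the density of $\bar E$ at $a$, for large $m$ this bound holds on a closed subset of $(-1,0]$ of measure $\ge1-2t_0$. Lemma 11(b) yields
$$|G(t)|\le R_-^{-m}e^{(2\epsilon-\kappa)m+o(m)}\qquad\text{for }|t|\le4t_0 .$$
Using density once more, choose $t\in(t_0,4t_0)$ with $b(t)\in E$. By (14.3) and (15.3),
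$$\Sigma_m(b(t))\le R_-^{-m}e^{(2\epsilon-\kappa)m+o(m)}.$$
But $R(a)\le R_-e^{3\epsilon}$, so (14.4) gives
$$\Sigma_m(b(t))\ge R_-^{-m}e^{-3\epsilon m+o(m)}.$$
Since $5\epsilon<\kappa$, these inequalities are incompatible for large $m$. The proof of Theorem 6 is complete. ∎

**16 Remarks.**

(a) Let $r<e^{\chi/2}$. By Theorem 6(a),
$$\int(A\circ f^n)\,B\,\rho\,dx=\sum_iP_i(n)z_i^{-n}+O(r^{-n}),$$
where the $z_i$ are the finitely many zeros of $d$ in $|z|\le r$, and the $P_i$ are polynomials. For the observables of Theorem 6(b), no finite expansion of this form holds with $r>e^{\chi/2}$, whatever numbers $z_i$ are used. In particular their correlations cannot approach a constant, or a periodic sequence, at an exponential rate faster than $e^{-n\chi/2}$.

(b) For the parameters of Theorem 6(c), $\limsup|\gamma_n|^{1/n}=e^{-\chi/2}$. This is the exact exponential rate of convergence of the cycle expansion of $d$ at $z=1$. For an analytic expanding map the convergence is superexponential.

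(c) Some restriction on the parameter is needed in (b) and (c). For $a=2$ we have $R=2$. The substitution $x=-2\cos\vartheta$ gives $t_n=2^n/(2^n+1)$, hence
$$d(z)=\prod_{k\ge0}(1-2^{-k}z)^{(-1)^k}.$$
This function has a pole at $z=R$, but is meromorphic in the whole plane. The same substitution shows that $\mathcal C_{AB}$ has no singularity other than $z=1$ when $A,B$ are smooth.

**17 Discussion.**

The weakly expanding periodic orbits of $f$ play no role in the final answer. They affect only the background, and the smoothness of the background removes their effect. What remains is the weight of the spikes. By (F4), this weight is typically fixed by an average quantity, the Lyapunov exponent of the a.c.i.m.

Our results have the following limits. The natural boundary of $\mathcal C_{AB}$ is obtained for generic $A$, and we have not decided the case of a prescribed observable such as $A(x)=B(x)=x$. The natural boundary of $d$ is obtained for almost every parameter, and the argument does not identify the exceptional ones. Finally, we do not know whether the zeros of $d$ accumulate on the circle $|z|=e^{\chi/2}$.

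**A Appendix** (proof of Lemma 11).

For subharmonic functions and the two-constants theorem we refer to [21].

(a) We may decrease $r_2$, so that $r_2<1-r_1$. The functions
$$u_n=n^{-1}\log|G_n|-\log|z|-\epsilon$$
are subharmonic and uniformly bounded above in $\Delta$. We have $\limsup u_n\le-\log^+|z|$ almost everywhere in $\Delta$. [For $|z|>1$ use the bound on $G_n$. For $|z|<1$ and $g(z)\ne0$ use the bound on $F_n$.] By dominated convergence, the positive part of $u_n+\log^+|z|$ tends to $0$ in $L^1(\Delta)$.

Let $\Delta'$ be the disc concentric with $\Delta$ of radius $r_2/4$. A disc of radius $r_2/2$ centered at a point of $\Delta'$ contains $\Delta'$ and is contained in $\Delta$. The mean value inequality thus gives, uniformly on $\Delta'$,
$$u_n\le-\kappa_1+o(1)\,,\qquad\kappa_1=\frac4{\pi r_2^2}\int_{\Delta'}\log^+|z|>0 .$$

Fix a closed disc $\Delta''\subset\Delta'\cap\Omega$. Fix also a compact annulus in $\Omega$ whose interior contains $\Delta''$ and the circle $|z|=r_1$. The subharmonic function $n^{-1}\log|F_n|-\log|z|-\epsilon$ is $\le o(1)$ on this annulus, and $\le-\kappa_1+o(1)$ on $\Delta''$. By the two-constants theorem it is $\le-\kappa+o(1)$ on $|z|=r_1$, where $\kappa>0$ depends only on $r_0,r_1,r_2$.

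(b) We may assume $M'=0$ and $M=1$. Suppose that $u\le K$ in $|t|<r$, with $K>0$, and that $u\le0$ on a subset of $(-r,0]$ of measure $\ge r/2$. At least $r/4$ of this measure lies in $[-3r/4,0]$. The Poisson formula for the upper half-disc then gives $u\le(1-\nu')K$ on $|t-ir/4|\le r/8$. The two-constants theorem gives in turn $u\le(1-\nu)K$ on $|t|\le r/2$. Here $\nu',\nu\in(0,1)$ are absolute constants.

Choose $l\ge1$ with $(1-\nu)^l\le\epsilon'$, and put $t_0=2^{-l-2}$. The preceding step applies for $r=1,\frac12,\dots,2^{1-l}$, because $r-2t_0\ge r/2$ for these values. It yields $u\le(1-\nu)^l$ for $|t|\le2^{-l}=4t_0$. ∎
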